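\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumerate}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\row}{Row}
\DeclareMathOperator{\Rvac}{Rvac}
\DeclareMathOperator{\NC}{NC}
\DeclareMathOperator{\NN}{NN}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Pan}{\mathfrak{P}}
\newcommand{\KK}{\mathfrak{K}}
\newcommand{\QQ}{\mathfrak{Q}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\Cu}{\mathcal{C}}
\newcommand{\T}{\mathsf{T}}

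\title[Panyushev's duality in all types]{Symmetry of Narayana numbers and Panyushev's duality in all types}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Coxeter--Catalan combinatorics, root posets, nonnesting partitions, noncrossing partitions, rowvacuation, primitive vector field}

\begin{document}

\begin{abstract}
A root poset of rank $r$ has as many antichains of size $k$ as of size $r-k$. Panyushev conjectured that this is explained by a natural involution with a prescribed list of properties. Defant and Hopkins showed that rowvacuation is such an involution in the classical types, and that it fails in types $F_4$, $E_6$, $E_7$, and $E_8$.

We construct an involution with all of Panyushev's properties for every root system, by a single rule that reduces to rowvacuation in the classical types. The main ingredient is a uniform bijection between nonnesting and noncrossing partitions that preserves parabolic type. We realize the two sets as two fibers of an explicit algebraic curve over the affine line, and the bijection is path lifting.
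\end{abstract}

\maketitle

\section{Introduction and statements of results}\label{sec:intro}

Let $\Phi$ be an irreducible crystallographic root system of rank $r$, with Weyl group $W$, degrees $d_1\le\dots\le d_r$, and Coxeter number $h=d_r$. The number
\[\Cat(W)\coloneqq\prod_{j=1}^r\frac{d_j+h}{d_j}\]
counts two well-known families:
\begin{itemize}
\item the set $\NN(W)$ of \emph{nonnesting partitions}, which are the antichains of the root poset $\Phi^+$;
\item the set $\NC(W)$ of \emph{noncrossing partitions}, which are the elements below a fixed Coxeter element $c$ in absolute order.
\end{itemize}
An antichain $A$ determines the subspace $A^\perp$, and an element $w$ determines its fixed space. In both cases the $W$-orbit of this subspace is called the \emph{type}. The type determines the size of $A$ and the reflection length of $w$.

Athanasiadis and Reiner~\cite{AR} checked case by case that the two families have the same number of members of each type. Uniform enumerative proofs came much later: see Galashin, Lam, Trinh, and Williams~\cite{GLTW} for the total count, and Douvropoulos and Josuat-Verg\`es~\cite{DJV} for the count by type. Since $\NC(W)$ is self-dual, it follows that antichains of sizes $k$ and $r-k$ are equinumerous. This is the symmetry of the \emph{$W$-Narayana numbers}. The problem of explaining it on the nonnesting side is raised in~\cite[Remark~5.10]{FR}, and Panyushev proposed the following answer.

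\begin{conj}[{Panyushev~\cite[Conjecture~6.1]{Pan}}]\label{conj:intro}
Every root system has a natural involution $\Pan$ of $\NN(W)$ such that $\#A+\#\Pan(A)=r$ for all $A$.
\end{conj}

The full conjecture also prescribes the behavior of $\Pan$ with respect to root lengths, heights, and parabolic subsystems; we state it as Conjecture~\ref{conj:pan}. Panyushev found $\Pan$ in types $A$, $B$, $C$, and $G_2$. Hopkins and Joseph~\cite{HJ} identified his type $A$ map with \emph{rowvacuation} $\Rvac$, an involution defined on the antichains of any ranked poset. Defant and Hopkins~\cite{DH} then proved that $\Rvac$ has all the required properties in every classical type. They also found that the identity $\#A+\#\Rvac(A)=r$ fails in types $F_4$, $E_6$, $E_7$, and $E_8$, and they asked whether rowvacuation could be modified to cover these types. Our main result does this.

\begin{thm}\label{thm:main}
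For every crystallographic root system, the rule given in Section~\ref{sec:proof} defines an involution $\Pan$ of $\NN(W)$ with all the properties in Conjecture~\ref{conj:pan}. It commutes with the automorphisms of the Dynkin diagram, and it equals $\Rvac$ in types $A$, $B$, $C$, $D$, and $G_2$.
\end{thm}

The bare existence of such an involution could be deduced from the known enumeration by matching antichains arbitrarily. The content of Theorem~\ref{thm:main} is the rule. It is the same for all types, and it makes no arbitrary matching.

The rule rests on a second result. It is noted in~\cite[\S1]{DH} that a uniform type-preserving bijection between $\NN(W)$ and $\NC(W)$ would explain the Narayana symmetry, and that none was known. The bijection of Armstrong, Stump, and Thomas~\cite{AST} has a uniform characterization, but its existence is checked case by case, and it does not send size to length. See~\cite{Charmed} for a recent account of this problem and for progress in type $A$.

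\begin{thm}\label{thm:bij}
The construction of Section~\ref{sec:curve} gives a type-preserving bijection $\NN(W)\to\NC(W)$. Neither the construction nor the proof uses the classification of root systems.
\end{thm}

Here is the idea. An antichain $A$ is encoded by the point that minimizes
\begin{equation}\label{eq:energy}
\sum_{\alpha\in\Phi^+}\Big(\tfrac12\alpha(x)^2-\log\alpha(x)\Big)
\end{equation}
among the strictly dominant $x$ with $\beta(x)=1$ for all $\beta\in A$. By work of Bessis~\cite{Bes}, noncrossing partitions are encoded by a finite subset $\ZZ$ of the complex orbit space of $W$, and $\ZZ$ has an evident involution. We show that $\ZZ$ is the zero set of a polynomial vector field and that all of these zeros are simple. We then deform the equations of the minimizers into the equations of $\ZZ$, and we prove that the solutions at the two ends are matched by the deformation.

The resulting maps are geometric. We do not have a toggle description of $\Pan$ in types $F_4$, $E_6$, $E_7$, and $E_8$, and we have not tabulated it there. The next result shows that some feature of rowvacuation has to be given up in these types. Here $\row$ denotes rowmotion, which rowvacuation conjugates to its inverse.

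\begin{prop}\label{prop:nogo}
In types $F_4$, $E_6$, $E_7$, and $E_8$, no involution as in Conjecture~\ref{conj:pan} satisfies $\Pan\cdot\row=\row^{-1}\cdot\Pan$.
\end{prop}

\begin{remark}
Several earlier ideas enter the proofs. The matrices of Section~\ref{sec:orbit} belong to Saito's flat structure on the orbit space~\cite{Sai,Dub}, and the vector field $U^2e$ used there is a multiple of the square of the Euler field of this Frobenius manifold. Armstrong, Reiner, and Rhoades~\cite{ARR} conjectured that noncrossing partitions index the orbits of fixed points of an equivariant polynomial map of degree $h+1$. Gordon and Ripoll proposed to approach that conjecture through Bessis's theory (see~\cite{DouP}), and Douvropoulos~\cite{Dou} expressed the count by type in terms of fibers of the Lyashko--Looijenga map. Indexing regions of an arrangement by critical points follows Varchenko~\cite{Var}. Lemma~\ref{lem:return} is a form of the involution principle of Garsia and Milne~\cite{GM}.
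\end{remark}

Section~\ref{sec:posets} recalls rowvacuation and the precise conjecture. Section~\ref{sec:orbit} studies the set $\ZZ$. Section~\ref{sec:curve} constructs the deformation and proves Theorem~\ref{thm:bij}. Section~\ref{sec:proof} proves Theorem~\ref{thm:main} and Proposition~\ref{prop:nogo}.

\section{Posets}\label{sec:posets}

\subsection{Root posets}

In this section $\Phi$ may be reducible. Let $\Pi$ be the set of simple roots. For positive roots, $\alpha\le\beta$ means that $\beta-\alpha$ is a nonnegative combination of $\Pi$. We write $\Phi^+(k)$ for the antichain of roots of height $k$. For $J\subseteq\Pi$, let $\Phi_J$ be the parabolic subsystem spanned by $J$. A subscript $J$ on an operator means that it is computed in $\Phi_J^+$. We will use the following count, whose proof is uniform.

\begin{thm}[{\cite{Hai,CP}}]\label{thm:count}
If $\Phi$ is irreducible, then $\#\NN(W)=\Cat(W)$.
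\end{thm}

The \emph{support} of an antichain is the set of simple roots lying weakly below one of its elements. An antichain is a \emph{core} if its support is $\Pi$ and it contains no simple root. Every antichain $A$ can be written uniquely as
\begin{equation}\label{eq:decomp}
A=S\cup A^\circ,\qquad \Pi=S\sqcup J\sqcup T,\qquad A^\circ\text{ a core of }\Phi_J^+.
\end{equation}
Indeed, $S=A\cap\Pi$ and $J$ is the support of $A\setminus S$. Conversely, all such data give an antichain, and it is a core exactly when $J=\Pi$.

Two antichains $A$ and $A'$ are \emph{complementary} if, in each irreducible component of $\Phi$, the multiset union $A\sqcup A'$ has as many roots of each length as $\Pi$ has.

\subsection{Rowmotion and rowvacuation}

\emph{Rowmotion} sends an antichain $A$ to the set of minimal elements of the complement of the order ideal generated by $A$. The \emph{toggle} at $\alpha$ replaces $A$ by its symmetric difference with $\{\alpha\}$ if the result is an antichain, and otherwise does nothing. Let $\tau_k$ be the product of the toggles at the roots of height $k$, and let $m$ be the largest height. \emph{Rowvacuation} is
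\[\Rvac\coloneqq(\tau_m)(\tau_m\tau_{m-1})\cdots(\tau_m\tau_{m-1}\cdots\tau_1).\]
It acts separately on the components of $\Phi$ and commutes with diagram automorphisms.

\begin{thm}[{\cite[\S\S1--2]{DH}}]\label{thm:DH}
Rowvacuation has the following properties.
\begin{enumerate}[(a)]
\item It is an involution, and $\Rvac\cdot\row=\row^{-1}\cdot\Rvac$.
\item In the notation of~\eqref{eq:decomp}, $\Rvac(A)=T\cup\Rvac_J(A^\circ)$.
\item If $\Phi$ is irreducible, then $\Rvac(\Phi^+(k))=\Phi^+(h+1-k)$ for $1\le k\le h$.
\item In types $A$, $B$, $C$, $D$, and $G_2$, every antichain $A$ is complementary to $\Rvac(A)$. In each of the types $F_4$, $E_6$, $E_7$, and $E_8$, some antichain has $\#A+\#\Rvac(A)\ne r$.
\end{enumerate}
\end{thm}

Part (b) is the iterated form of the parabolic recursion in~\cite[\S2.2]{DH}. It shows that $\Rvac$ preserves the set of non-cores, and hence also the set of cores.

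\subsection{Panyushev's duality conjecture}

We use the formulation of~\cite[\S2.3]{DH}.

\begin{conj}[{Panyushev~\cite[Conjecture~6.1]{Pan}}]\label{conj:pan}
One can assign to every root system an involution $\Pan$ of its antichains that acts separately on irreducible components and, for irreducible $\Phi$, satisfies:
\begin{enumerate}[(i)]
\item $\#A+\#\Pan(A)=r$;
\item $A\sqcup\Pan(A)$ has as many long roots and as many short roots as $\Pi$;
\item $\Pan(\Phi^+(k))=\Phi^+(h+1-k)$ for $1\le k\le h$;
\item if $\alpha\in A\cap\Pi$, then $\Pan(A)=\Pan_{\Pi\setminus\{\alpha\}}(A\setminus\{\alpha\})$;
\item if $\alpha\in\Pi$ is not in the support of $A$, then $\Pan(A)=\{\alpha\}\cup\Pan_{\Pi\setminus\{\alpha\}}(A)$.
\end{enumerate}
\end{conj}

Conditions (i) and (ii) say that $A$ and $\Pan(A)$ are complementary. The next lemma says that this is compatible with (iii).

\begin{lemma}\label{lem:heights}
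If $\Phi$ is irreducible and $1\le k\le h$, then $\Phi^+(k)$ and $\Phi^+(h+1-k)$ are complementary.
\end{lemma}

\begin{proof}
The number of roots of height $k$ is $\#\{j:m_j\ge k\}$, where the multiset of exponents $m_j$ is invariant under $m\mapsto h-m$; see~\cite[\S\S3.16--3.20]{Hum}. Hence there are $\#\{j:m_j<k\}$ roots of height $h+1-k$, and the two numbers add up to $r$. The short roots are counted by the same formula with the exponents replaced by $(n)$ in $B_n$, by $(2,4,\dots,2n-2)$ in $C_n$, by $(4,8)$ in $F_4$, and by $(3)$ in $G_2$. Each of these lists is invariant under $m\mapsto h-m$ and has one entry for each short simple root.
\end{proof}

\section{Noncrossing partitions and the orbit space}\label{sec:orbit}

In this section and the next, $\Phi$ is irreducible, and $\ii=\sqrt{-1}$.

\subsection{Invariants}

Let $V$ be the complexified span of $\Phi$, with the complex bilinear extension $\langle\cdot,\cdot\rangle$ of the invariant inner product. Write $\alpha(x)=\langle\alpha,x\rangle$, and scale the form so that $\sum_{\alpha\in\Phi^+}\alpha(x)^2=\langle x,x\rangle$. Put $\Delta=\prod_{\alpha\in\Phi^+}\alpha$, and call $x$ \emph{regular} if $\Delta(x)\neq0$. For $x\in V$, let $\Phi_x$ be the set of roots vanishing at $x$. The stabilizer $W_x$ is the Weyl group of $\Phi_x$, and we call its fixed space the \emph{flat} of $x$.

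Choose real homogeneous basic invariants $f_1,\dots,f_r$ of degrees $d_1,\dots,d_r$. They give the quotient map $\pi\colon V\to V/W=\CC^r$. We regard invariant functions as functions on $V/W$. Let $J(x)$ be the Jacobian matrix of $\pi$ in real orthonormal coordinates, and let $e=(0,\dots,0,1)^\T$, which is Saito's \emph{primitive vector field}. We use the following standard facts; see~\cite[Chapters~V and~VI]{Bou}, \cite[Chapter~3]{Hum}, and~\cite{Sol}.
\begin{enumerate}[({I}1)]
\item $\det J$ is a nonzero multiple of $\Delta$, we have $2\sum_j d_j=r(h+2)$, and $d_j<h$ for $j<r$.
\item Every equivariant polynomial vector field on $V$ is a combination of the gradients $\nabla f_j$ with invariant polynomial coefficients.
\item The map $V/W_x\to V/W$ is a local isomorphism at the image of $x$. So a $W_x$-invariant holomorphic function near $x$ is a holomorphic function on $V/W$ near $\pi(x)$. In particular, the vectors $\nabla f_j(x)$ span the flat of $x$.
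\item A Coxeter element $c$ fixes no nonzero vector, and it has a regular eigenvector $z$ with eigenvalue $\exp(2\pi\ii/h)$. Consequently $\pi(z)=f_r(z)e\neq0$.
\item If $O\subseteq\Phi$ is the set of roots of one length and $r_O=\#(O\cap\Pi)$, then $\#O=hr_O$.
\end{enumerate}

Let $v=\pi(x)$. The \emph{type} of $v$ is the $W$-orbit of the flat of $x$. We write $k(v)$ for the rank of $\Phi_x$, and $k_O(v)$ for the number of simple roots of $\Phi_x$ that lie in $O$.

A vector field $Y$ on $V/W$ has a \emph{lift} $\widetilde Y=J^{-1}Y$, defined at the regular points of $V$. Let $D$ be the lift of $e$, and define $r\times r$ matrices by
\[G_{jk}=\langle\nabla f_j,\nabla f_k\rangle,\qquad B=\frac{\partial G}{\partial f_r},\qquad \Gamma_{jk}=\langle\nabla f_j,\Hess(f_k)D\rangle.\]
The next lemma goes back to Saito~\cite{Sai}. We include the short proof.

\begin{lemma}\label{lem:saito}
The entries of $B$ and $\Gamma$ are polynomials in $f_1,\dots,f_{r-1}$, and $\det B$ and $\det\Gamma$ are nonzero constants.
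\end{lemma}

\begin{proof}
By (I2), $\Hess(f_k)\nabla f_j=\sum_l a_l\nabla f_l$ with invariant polynomials $a_l$. Since $\langle\nabla f_l,D\rangle=\delta_{lr}$ and the Hessian is symmetric, $\Gamma_{jk}=a_r$. Both $B_{jk}$ and $\Gamma_{jk}$ are homogeneous of degree $d_j+d_k-2-h<h$, so they do not involve $f_r$. By (I1), both determinants have degree $0$.

At the point $z$, the matrix $G=JJ^\T$ is invertible and equals $f_r(z)B$. Euler's identity gives $D(z)=z/(hf_r(z))$, so $\Gamma_{jk}=(d_k-1)G_{jk}/(hf_r(z))$ at $z$. Thus $B$ and $\Gamma$ are invertible at $z$.
\end{proof}

We can therefore define two real polynomial matrices on $V/W$:
\[U\coloneqq GB^{-1},\qquad R\coloneqq\Gamma^\T B^{-1}.\]
The entry $U_{jk}$ has degree $d_j-d_k+h$, and $R_{jk}$ has degree $d_j-d_k$. The \emph{spectrum} of $v\in V/W$ is the multiset of eigenvalues of $U(v)$. Because $B$ does not involve $f_r$,
\begin{equation}\label{eq:shift}
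U(v+se)=U(v)+s\qquad(s\in\CC).
\end{equation}
Let $X$ be the flat of $x$ and $v=\pi(x)$. By (I3), $\im J(x)^\T=X$ and $\ker J(x)=X^\perp$. Since $X$ is defined over $\mathbb{R}$, we have $X\cap X^\perp=0$. So $\pi|_X$ is an immersion at $x$, and
\begin{equation}\label{eq:image}
\im U(v)=\im G(v)=J(x)X,\qquad \dim\ker U(v)=k(v).
\end{equation}

The following lemma refines a result of Bessis~\cite{Bes} by root length.

\begin{lemma}\label{lem:sum}
For every $v\in V/W$ and every length class $O$, we have $\sum_{s\in\CC}k_O(v-se)=r_O$. The matrix $U(v)$ is diagonalizable, and $s$ has multiplicity $k(v-se)$ in its spectrum.
\end{lemma}

\begin{proof}
The invariant $\delta_O=\prod_{\alpha\in O}\alpha$ has degree $hr_O$ and is nonzero at $z$. Hence $s\mapsto\delta_O(v-se)$ is a polynomial of degree $r_O$.

We claim that $\delta_O$, as a function on $V/W$, vanishes to order at least $k_O(\pi(x))$ at any point $\pi(x)$. Near $x$, it is a unit times the product of the factors $\prod_{\alpha\in O\cap\Phi'}\alpha$, where $\Phi'$ runs over the components of $\Phi_x$. Suppose $\Phi'$ has Coxeter number $h'$ and has $k'$ simple roots in $O$. By (I5), its factor has degree $h'k'$. It is a polynomial in the basic invariants of $\Phi'$, which have degree at most $h'$, so each monomial contains at least $k'$ of them. By (I3), these invariants are holomorphic functions on $V/W$ that vanish at $\pi(x)$. This proves the claim, and therefore
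\begin{equation}\label{eq:upper}
\textstyle\sum_s k_O(v-se)\le r_O .
\end{equation}

For the reverse inequality, consider the covering $\pi$ over the line $\{v-se\}$, with the values of $s$ in the spectrum removed. The monodromy of a small loop around such an $s$ stabilizes a point above $v-se$, so its fixed space has codimension at most $k(v-se)$. A product of these monodromies, one for each $s$, is the monodromy of a large circle. Moving $v$ to $0$ makes this circle freely homotopic to a circle in the line $\CC e$, which lifts to a rotation of a multiple of $z$ through the angle $2\pi/h$. Its monodromy is thus conjugate to $c^{\pm1}$ and fixes no nonzero vector. Hence $\sum_s k(v-se)\ge r$.

It follows that \eqref{eq:upper} is an equality for every $O$. By \eqref{eq:shift} and~\eqref{eq:image}, $k(v-se)$ is the dimension of the $s$-eigenspace of $U(v)$, and these dimensions add up to $r$.
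\end{proof}

\begin{remark}[Normalization]\label{rem:normal}
A change of real basic invariants multiplies $e$ by a real scalar. If $e$ is unchanged, then the Jacobian matrix $M$ of the change does not involve $f_r$, and each of $G$, $B$, $\Gamma$ transforms by $N\mapsto MNM^\T$. So $U$ and $R$ are endomorphisms of the tangent bundle of $V/W$ that depend only on $e$.

Any real scaling of $e$ works in what follows, but we fix one. We first require $\det U=\pm\Delta^2$, which determines $e$ up to sign. Let $\alpha$ be a simple root that is not orthogonal to the highest root; it is unique outside type $A$. By Lemma~\ref{lem:sum}, $e$ is transverse to the image of the open facet $\alpha=0$ of the dominant chamber. We choose the sign for which $e$ points into the image of the chamber there.
\end{remark}

\subsection{The set $\ZZ$ and its involution}

Define
\[\ZZ\coloneqq\{v\in V/W:\text{every eigenvalue of }U(v)\text{ is }0\text{ or }\ii\},\qquad v^*\coloneqq\overline{v}+\ii e.\]

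\begin{prop}\label{prop:star}
The map $v\mapsto v^*$ is an involution of $\ZZ$, and $k_O(v)+k_O(v^*)=r_O$ for all $v\in\ZZ$ and all $O$.
\end{prop}

\begin{proof}
Clearly $v^{**}=v$. Since $U$ is real, \eqref{eq:shift} shows that the spectrum of $v^*$ arises from that of $v$ by $u\mapsto\overline u+\ii$, which swaps $0$ and $\ii$. The point $v^*$ is the complex conjugate of $v-\ii e$, so these two points have the same type. Now apply Lemma~\ref{lem:sum}.
\end{proof}

\begin{example}
In rank two, take $f_1=\frac12(x_1^2+x_2^2)$ and $f_2=\frac a2\big((x_1+\ii x_2)^h+(x_1-\ii x_2)^h\big)$ with $a$ real. The spectrum is $f_2\pm a(2f_1)^{h/2}$. So $\ZZ$ consists of $0$, $\ii e$, and the $h$ points with $f_2=\ii/2$ and $a^2(2f_1)^h=-1/4$. The involution swaps $0$ with $\ii e$ and conjugates $f_1$ at the other points.
\end{example}

Bessis's \emph{trivialization theorem}~\cite{Bes} relates $\ZZ$ to noncrossing partitions. We use it as stated in~\cite[\S3.2, (P1)--(P3)]{Rip}; see also~\cite{Dou}. Consider a line parallel to $e$ that meets the discriminant $\{\Delta^2=0\}$ in $p$ distinct points. The monodromies along a standard system of loops around these points give a factorization $c=w_1\cdots w_p$ in which reflection lengths add. The length of $w_j$ is the multiplicity of the $j$th point, and $w_j$ has the same type as that point. The theorem says that the lines realizing a given configuration with multiplicities, up to translation, correspond bijectively to the factorizations with the given lengths. Its proof uses the number of reduced reflection factorizations of $c$, which has a uniform derivation~\cite{Mic}.

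Let $v\in\ZZ$ have $0<k(v)<r$. The line through $v$ meets the discriminant exactly at $v$ and $v-\ii e$, with multiplicities $k(v)$ and $r-k(v)$. We label $v$ by the factor attached to it. By Lemma~\ref{lem:sum}, the only other points of $\ZZ$ are $0$ and $\ii e$, which we label by $c$ and by the identity. The case $p=2$ of the trivialization theorem then reads as follows.

\begin{thm}[Bessis]\label{thm:bessis}
This labeling is a type-preserving bijection $\ZZ\to\NC(W)$.
\end{thm}

We need Theorem~\ref{thm:bessis} only to state Theorem~\ref{thm:bij} in terms of $\NC(W)$. The proof of Theorem~\ref{thm:main} does not use it.

\subsection{A vector field that vanishes on $\ZZ$}

A zero of a holomorphic vector field is \emph{simple} if the linearization there is invertible. Put
\[\Xi\coloneqq U(U-\ii)e.\]
By \eqref{eq:image}, $\Xi$ is tangent to $\pi(X)$ near $\pi(x)$ whenever $X$ is the flat of $x$.

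\begin{lemma}\label{lem:flow}
For a polynomial $\phi$ and $m\ge1$, the derivative of $\tr U^m$ along the vector field $\phi(U)e$ is $m\tr(U^{m-1}\phi(U))$. Thus, under the flow of $\phi(U)e$, the eigenvalues move by $\dot u=\phi(u)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:sum}, a point with a repeated eigenvalue lies in $\pi(X)+\CC e$ for some flat $X$ of codimension at least two. So it suffices to check the formula at a point $v$ with distinct eigenvalues. Let $u$ be one eigenvalue, viewed as a holomorphic function near $v$, and put $s=u(v)$. Write $v-se=\pi(x)$, and let $X$ be the flat of $x$. The function $u$ is constant on the germ of $\pi(X)+se$ through $v$. By \eqref{eq:shift} and~\eqref{eq:image}, $du$ therefore vanishes on $\im(U(v)-s)$. Also $du(e)=1$ by \eqref{eq:shift}. Hence $du(\phi(U)e)=\phi(s)$. Summing over the eigenvalues gives the formula. The last assertion follows because the power sums determine the spectrum.
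\end{proof}

\begin{prop}\label{prop:zeros}
The zero set of $\Xi$ is $\ZZ$, and $\#\ZZ=\Cat(W)$. If $\pi(x)\in\ZZ$ and $X$ is the flat of $x$, then the restriction of $\Xi$ to the germ of $\pi(X)$ has a simple zero at $\pi(x)$.
\end{prop}

\begin{proof}
If $v\in\ZZ$, then $U(U-\ii)=0$ at $v$ because $U(v)$ is diagonalizable. Conversely, if $\Xi(v)=0$, then Lemma~\ref{lem:flow} gives $\sum_u u^{m-1}\cdot u(u-\ii)=0$ for all $m\ge1$, the sum being over the spectrum. By Vandermonde, every eigenvalue is $0$ or $\ii$.

The $j$th component of $\Xi$ has leading homogeneous part $(U^2e)_j$, of degree $d_j+h$. If $U^2e$ vanishes at $v$, then the same argument shows that all eigenvalues are $0$, so $k(v)=r$ and $v=0$. By the weighted B\'ezout theorem, $\Xi$ has finitely many zeros, and their number with multiplicity is $\prod_j(d_j+h)/d_j$. It remains to prove simplicity.

Fix $v_0=\pi(x)\in\ZZ$. Let $Y_0$ be the image of a small neighborhood of $x$ in its flat. Define $Y_1$ by doing the same for $v_0-\ii e$ and translating by $\ii e$. These are smooth germs through $v_0$. Their tangent spaces at a point $v$ are $\im U(v)$ and $\im(U(v)-\ii)$, respectively. So $\Xi$ is tangent to both, and the tangent space of $V/W$ at $v_0$ is $T_{v_0}Y_0\oplus T_{v_0}Y_1$. Let $\Lambda$ be the linearization of $\Xi$ at $v_0$. It preserves both summands, and we show that it is invertible on each.

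We may assume $\dim Y_0>0$. On $Y_0$ the eigenvalue $0$ has constant multiplicity, and the other eigenvalues are close to $\ii$. Let $\mu(v)$ be their largest distance from $\ii$. Since $\ZZ$ is finite, $\mu$ vanishes only at $v_0$. Under the real flow of $\ii\Xi$ we have $\dot u=\ii u(u-\ii)$, so
\[\tfrac{d}{d\tau}\log|u-\ii|=\operatorname{Re}(\ii u)\le-\tfrac12\]
for $u$ close to $\ii$. Take a small closed ball around $v_0$ in $Y_0$, and take $\varepsilon>0$ less than the minimum of $\mu$ on its boundary. The part of the ball where $\mu<\varepsilon$ is preserved by the forward flow, and it converges uniformly to $v_0$. By the Cauchy estimates, $\exp(\ii\tau\Lambda)\to0$ on $T_{v_0}Y_0$ as $\tau\to+\infty$. Thus $\Lambda$ is invertible on $T_{v_0}Y_0$.

On $Y_1$ the eigenvalue $\ii$ has constant multiplicity, and the other eigenvalues are close to $0$, where $\frac{d}{d\tau}\log|u|\ge\frac12$. The same argument with the backward flow shows that $\Lambda$ is invertible on $T_{v_0}Y_1$.
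\end{proof}

\section{The bijection}\label{sec:curve}

\subsection{Projecting to a flat}

Lifts of polynomial vector fields have poles along the reflecting hyperplanes, but some of their components do not.

\begin{lemma}\label{lem:regular}
Let $Y$ be a polynomial vector field on $V/W$. Then $\langle x,\widetilde Y(x)\rangle$ is a polynomial. If $p\in V$ and $\xi$ lies in the flat of $p$, then $\langle\xi,\widetilde Y\rangle$ extends holomorphically to a neighborhood of $p$.
\end{lemma}

\begin{proof}
These functions are the derivatives along $Y$ of $\frac12\langle x,x\rangle$ and of $\langle\xi,x\rangle$. The first is a polynomial on $V/W$. The second is holomorphic on $V/W$ near $\pi(p)$ by (I3).
\end{proof}

Let $K$ be the lift of $R(U-\ii)e$. We have $K=K_1-\ii K_2$, where the lifts $K_1$ of $RUe$ and $K_2$ of $Re$ are homogeneous of degrees $1$ and $1-h$. For a flat $X$, let $P_X$ be the orthogonal projection onto $X$. By Lemma~\ref{lem:regular}, $P_XK$ is holomorphic away from the reflecting hyperplanes that do not contain $X$. The factor $R$ is chosen to make the next lemma true.

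\begin{lemma}\label{lem:project}
Let $X$ be the flat of $x_0$. Then $P_XK(x_0)=0$ if and only if $\pi(x_0)\in\ZZ$. In this case $x_0$ is a simple zero of the vector field $P_XK$ on $X$.
\end{lemma}

\begin{proof}
For $\xi\in X$, regard $\langle\xi,x\rangle$ as a holomorphic function on $V/W$ near $\pi(x_0)$, and let $y_\xi$ be the column of its partial derivatives with respect to $f_1,\dots,f_r$. Then $J^\T y_\xi=\xi$. Put $y'_\xi=\partial y_\xi/\partial f_r$. Differentiating $J^\T y_\xi=\xi$ along $D$ and multiplying by $J$ gives
\begin{equation}\label{eq:GM}
\Gamma y_\xi=-Gy'_\xi .
\end{equation}
This holds at regular points, and hence on a whole neighborhood of $\pi(x_0)$. As $G$ is symmetric, it follows that
\begin{equation}\label{eq:pair}
\langle\xi,K\rangle=y_\xi^\T\,\Gamma^\T B^{-1}(U-\ii)e=-(y'_\xi)^\T\,GB^{-1}(U-\ii)e=-(y'_\xi)^\T\,\Xi .
\end{equation}

At a point $x\in X$ near $x_0$, consider the pairing $(\xi,\eta)\mapsto(y'_\xi)^\T\eta$ between $X$ and $\im G=J(x)X$. If $\xi$ pairs to zero with all of $\im G$, then $Gy'_\xi=0$. By \eqref{eq:GM} and Lemma~\ref{lem:saito} we get $y_\xi=0$, and so $\xi=0$. The two spaces have the same dimension, so the pairing is perfect. Thus \eqref{eq:pair} says that, near $x_0$, the field $P_XK$ on $X$ is an invertible holomorphic matrix applied to the restriction of $\Xi$ to $\pi(X)$. The lemma now follows from Proposition~\ref{prop:zeros}.
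\end{proof}

\subsection{The curve}

For $t\in\CC$, define the $W$-equivariant rational vector field
\[F_t(x)\coloneqq(1-t)\Big(x-\sum_{\alpha\in\Phi^+}\frac{\alpha}{\alpha(x)}\Big)+tK(x).\]
A \emph{parabolic base} is a set $I\subseteq\Phi$ that is $W$-conjugate to a subset of $\Pi$. It is a simple system for the set $\Phi_I$ of roots in its span. We write $W_I$ for the Weyl group of $\Phi_I$, and we put $X_I=I^\perp$ and $P_I=P_{X_I}$. A \emph{solution} for $(t,I)$ is a point $x\in V$ such that
\begin{equation}\label{eq:system}
\beta(x)=1-t\ \ (\beta\in I),\qquad \alpha(x)\neq0\ \ (\alpha\in\Phi\setminus\Phi_I),\qquad P_IF_t(x)=0.
\end{equation}
The first condition defines an affine space parallel to $X_I$. Under the second condition, $P_IF_t$ is holomorphic at $x$, so it is a vector field on an open subset of this affine space. The solution is \emph{simple} if it is a simple zero of this field. For $t\ne1$ every solution is regular, because a root of $\Phi_I$ takes the value $1-t$ times its height relative to $I$.

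Let $\Cu$ be the set of triples $(t,I,x)$ such that $x$ is a simple solution for $(t,I)$, and let $\Cu_t$ be its fiber over $t$. By the implicit function theorem, $\Cu$ is a smooth algebraic curve, possibly disconnected, and the projection $\Cu\to\CC$ is a local homeomorphism. The group $W$ acts on each fiber. This action is free, since an element fixing $(I,x)$ lies in $W_x\subseteq W_I$ and preserves the simple system $I$.

\begin{lemma}\label{lem:one}
The map $(1,I,x)\mapsto\pi(x)$ induces a bijection $\Cu_1/W\to\ZZ$, and $\pi(x)$ has the type of $X_I$.
\end{lemma}

\begin{proof}
For $t=1$, the first two conditions of \eqref{eq:system} say that $X_I$ is the flat of $x$. By Lemma~\ref{lem:project}, the third says that $\pi(x)\in\ZZ$, and then the solution is simple. For a given $x$, the possible $I$ are the simple systems of $\Phi_x$, and $W_x$ permutes these transitively.
\end{proof}

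\begin{lemma}\label{lem:zero}
Every solution for $t=0$ is real and simple. Each $W$-orbit in $\Cu_0$ has a unique member $(0,I,x)$ with $x$ dominant. For this member $I$ is an antichain, and the resulting map $\Cu_0/W\to\NN(W)$ is injective.
\end{lemma}

\begin{proof}
Let $x$ be a solution for $(0,I)$, with imaginary part $b$. Since $\beta(x)=1$ for $\beta\in I$, we have $b\in X_I$. Taking the imaginary part of $\langle b,F_0(x)\rangle=0$ gives
\[\langle b,b\rangle+\sum_{\alpha\in\Phi^+}\frac{\alpha(b)^2}{|\alpha(x)|^2}=0,\]
so $b=0$. On the real points, $F_0$ is the gradient of $\frac12\langle x,x\rangle-\log|\Delta(x)|$, which has positive definite Hessian. So $x$ is simple, and each open Weyl chamber contains at most one solution for $(0,I)$.

As $x$ is real and regular, exactly one element of $W$ makes it dominant. If $x$ is strictly dominant, then $\beta(x)=1$ forces $\beta\in\Phi^+$, and $\beta<\gamma$ forces $\beta(x)<\gamma(x)$. Thus $I$ is an antichain, and it determines $x$ by the previous paragraph.
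\end{proof}

The dominant point in Lemma~\ref{lem:zero} is the minimizer of \eqref{eq:energy} described in the introduction. The key step is that no further solutions appear when $t$ moves away from $0$.

\begin{lemma}\label{lem:escape}
For all $t$ sufficiently close to $0$, we have $\#\Cu_t=\#\Cu_0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:zero}, there are finitely many solutions for $t=0$, and they are simple. So each has a neighborhood containing exactly one solution, which is simple, for all small $t$. It therefore suffices to prove the following: if $t_n\to0$ and $x_n$ is a solution for $(t_n,I)$, then a subsequence of $(x_n)$ converges to a solution for $(0,I)$. We may assume $t_n\neq1$, so that $x_n$ is regular.

Suppose first that $(x_n)$ is unbounded. After passing to a subsequence, write $x_n=\tau_np_n$, where $\tau_n\to+\infty$ and $p_n$ converges to a vector $p$ of Hermitian norm $1$. Then $p\in X_I$. Since roots are real, $\overline p$ lies both in $X_I$ and in the flat of $p$. Dividing $\langle\overline p,F_{t_n}(x_n)\rangle=0$ by $\tau_n$ gives
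\[(1-t_n)\Big(\langle\overline p,p_n\rangle-\tau_n^{-2}\sum_{\alpha\in\Phi^+}\frac{\alpha(\overline p)}{\alpha(p_n)}\Big)+t_n\Big(\langle\overline p,K_1(p_n)\rangle-\ii\tau_n^{-h}\langle\overline p,K_2(p_n)\rangle\Big)=0.\]
The sum over $\alpha$ is bounded, because $\alpha(p)=0$ implies $\alpha(\overline p)=0$. The pairings with $K_1$ and $K_2$ are bounded by Lemma~\ref{lem:regular}. So the left side tends to $\langle\overline p,p\rangle=1$, a contradiction.

We may thus assume that $x_n\to p$, where $\beta(p)=1$ for $\beta\in I$. The vector $\xi_n=x_n-(1-t_n)p$ lies in $X_I$ and tends to $0$. Hence $\langle\xi_n,F_{t_n}(x_n)\rangle=0$, that is,
\[(1-t_n)\Big(\langle\xi_n,x_n\rangle-\sum_{\alpha\in\Phi^+}\frac{\alpha(\xi_n)}{\alpha(x_n)}\Big)+t_n\Big(\langle x_n,K(x_n)\rangle-(1-t_n)\langle p,K(x_n)\rangle\Big)=0.\]
Both pairings with $K$ are bounded by Lemma~\ref{lem:regular}. The ratio $\alpha(\xi_n)/\alpha(x_n)$ equals $1$ if $\alpha(p)=0$, and it tends to $0$ otherwise. So the left side tends to $-\#\{\alpha\in\Phi^+:\alpha(p)=0\}$. Therefore $p$ is regular, and by continuity it is a solution for $(0,I)$.
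\end{proof}

\begin{thm}\label{thm:cover}
There is a finite set $\Sigma\subset\CC\setminus\{0,1\}$ such that $\Cu/W\to\CC$ is a covering map of degree $\Cat(W)$ over $\CC\setminus\Sigma$. The map $\Cu_0/W\to\NN(W)$ is a bijection.
\end{thm}

\begin{proof}
The projection $\Cu\to\CC$ is algebraic and is nonconstant on every component. So there is a number $N$ such that $\#\Cu_t=N$ for all but finitely many $t$. Let $\Sigma$ be the set of exceptions. Since the projection is a local homeomorphism, no fiber has more than $N$ points, and the projection is a covering over $\CC\setminus\Sigma$. Lemma~\ref{lem:escape} shows that $N=\#\Cu_0$. Proposition~\ref{prop:zeros}, Lemmas~\ref{lem:one} and~\ref{lem:zero}, and Theorem~\ref{thm:count} now give
\[\Cat(W)=\#\ZZ=\#(\Cu_1/W)\le\frac{N}{\#W}=\#(\Cu_0/W)\le\#\NN(W)=\Cat(W).\]
So equality holds throughout, which proves both assertions.
\end{proof}

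In particular, we recover Sommers's theorem~\cite{Som} that every antichain is a parabolic base.

\begin{proof}[Proof of Theorem~\ref{thm:bij}]
For all sufficiently small $\varepsilon>0$, the paths $\tau\mapsto\tau+\ii\varepsilon\tau(1-\tau)$, $0\le\tau\le1$, avoid $\Sigma$ and are homotopic to each other in $\CC\setminus\Sigma$. Lifting any of them gives the same bijection
\[\Psi\colon\NN(W)=\Cu_0/W\longrightarrow\Cu_1/W=\ZZ.\]
The parabolic base $I$ is constant along a lifted path in $\Cu$. Hence $\Psi(A)$ has the type of $A^\perp$, by Lemma~\ref{lem:one}. Composing with the labeling of Theorem~\ref{thm:bessis} completes the proof.
\end{proof}

\begin{cor}\label{cor:K}
The map $\KK(A)\coloneqq\Psi^{-1}(\Psi(A)^*)$ is an involution of $\NN(W)$, and $A$ and $\KK(A)$ are always complementary.
\end{cor}

\begin{proof}
The antichain $A$ is a simple system of $\Phi_x$ for some $x$ above $\Psi(A)$. So $\#(A\cap O)=k_O(\Psi(A))$, and Proposition~\ref{prop:star} applies.
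\end{proof}

This is already a case-free bijective proof of the Narayana symmetry, refined by root length.

\section{Proof of Panyushev's conjecture}\label{sec:proof}

We do not know that $\KK$ satisfies conditions (iii)--(v) of Conjecture~\ref{conj:pan}. Rowvacuation satisfies these conditions, but not always (i) and (ii). The next lemma combines the two maps.

\begin{lemma}\label{lem:return}
Let $\KK$ be an involution of a finite set $\mathcal X$, and let $\QQ$ be an involution of a subset $\mathcal B$. For $A\in\mathcal X\setminus\mathcal B$, the sequence
\[\KK(A),\quad\KK\QQ\KK(A),\quad\KK\QQ\KK\QQ\KK(A),\quad\dots\]
eventually leaves $\mathcal B$. Sending $A$ to the first term outside $\mathcal B$ is an involution of $\mathcal X\setminus\mathcal B$.
\end{lemma}

\begin{proof}
Extend $\QQ$ by the identity outside $\mathcal B$, and put $\sigma=\QQ\KK$. The map described is the first return map of the permutation $\sigma$ to $\mathcal X\setminus\mathcal B$, so it is well defined. Let $A'=\sigma^m(A)$ be the first return. Since $\QQ\sigma\QQ=\sigma^{-1}$ and $\QQ$ fixes $A'$, we have $\sigma^j(A')=\QQ\sigma^{m-j}(A)$. This lies in $\mathcal B$ for $0<j<m$, and it equals $A$ for $j=m$.
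\end{proof}

\noindent\textbf{The rule.} We define $\Pan$ by induction on the rank. In rank zero it fixes the empty antichain. For reducible $\Phi$ it acts on each component separately. Let $\Phi$ be irreducible, and write $A$ as in~\eqref{eq:decomp}.
\begin{enumerate}[(R1)]
\item If $A$ is not a core, set $\Pan(A)=T\cup\Pan_J(A^\circ)$.
\item If $A$ is a core that is complementary to $\Rvac(A)$, set $\Pan(A)=\Rvac(A)$.
\item Let $\mathcal B$ be the set of antichains covered by (R1) and (R2), and let $\QQ$ be the map they define on $\mathcal B$. If $A\notin\mathcal B$, let $\Pan(A)$ be the first term of the sequence $\KK(A),\ \KK\QQ\KK(A),\ \dots$ that is not in $\mathcal B$, with $\KK$ as in Corollary~\ref{cor:K}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show by induction on the rank that $\Pan$ is a well-defined involution, that it preserves the set of cores, that $A$ and $\Pan(A)$ are complementary, and that
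\begin{equation}\label{eq:parabolic}
\Pan(S\cup A^\circ)=T\cup\Pan_J(A^\circ)
\end{equation}
for every decomposition~\eqref{eq:decomp}. These statements pass from the components to a reducible system, so assume that $\Phi$ is irreducible.

In (R1) we have $J\neq\Pi$, so $\Pan_J(A^\circ)$ is a core of $\Phi_J^+$ by induction. Thus (R1) swaps $S$ and $T$ and applies an involution to $A^\circ$. It is therefore an involution of the set of non-cores. The roots of $A^\circ\sqcup\Pan_J(A^\circ)$ have the same lengths as those of $J$, so $A$ and $\Pan(A)$ are complementary. By Theorem~\ref{thm:DH}(a) and (b), rule (R2) is an involution of the set of cores to which it applies. Hence $\QQ$ is an involution of $\mathcal B$ that sends each antichain to a complementary one.

By Lemma~\ref{lem:return}, rule (R3) is an involution of the remaining antichains, all of which are cores. It consists of an odd number of steps, each of which replaces an antichain by a complementary one. So $A$ and $\Pan(A)$ are complementary here too. Equation~\eqref{eq:parabolic} is (R1) for non-cores and is trivial for cores. This completes the induction and proves (i) and (ii).

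Removing a simple root $\alpha\in S$ from both $A$ and $\Pi$ leaves $J$, $T$, and $A^\circ$ unchanged, so \eqref{eq:parabolic} gives (iv). Removing a simple root $\alpha\in T$ from $\Pi$ gives (v) in the same way.

For (iii), rule (R1) swaps $\Phi^+(1)=\Pi$ and $\Phi^+(h)=\varnothing$. Let $2\le k\le h-1$. Every simple root lies on a saturated chain ending at the highest root, so $\Phi^+(k)$ has full support and is a core. By Theorem~\ref{thm:DH}(c) and Lemma~\ref{lem:heights}, rule (R2) applies to it and gives $\Phi^+(h+1-k)$.

In types $A$, $B$, $C$, $D$, and $G_2$, Theorem~\ref{thm:DH}(d) shows that (R2) applies to every core. The components of the proper parabolic subsystems are classical, so Theorem~\ref{thm:DH}(b) and induction give $\Pan=\Rvac$.

Finally, rowvacuation is canonically attached to $(\Phi,\Pi)$, and by Remark~\ref{rem:normal} so is $\KK$ outside type $A$. Rule (R3) is never used in type $A$. Hence $\Pan$ commutes with all isomorphisms of root systems that respect the simple roots.
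\end{proof}

\begin{remark}
The same device makes the bijection of Theorem~\ref{thm:bij} preserve support as well as type. Let $c$ be a product of the simple reflections, and let $c_J$ be its subword on $J$. The noncrossing partitions for $c$ that lie in $W_J$ are those of $W_J$ for $c_J$. Call the least $J$ with $w\in W_J$ the support of $w$. By induction on the rank, there is a bijection $\Theta'$, preserving type and support, between the members of $\NN(W)$ and $\NC(W)$ whose support is not full. Let $\Theta$ be the bijection of Theorem~\ref{thm:bij}. Given an antichain of full support, apply $\Theta$, and then apply $\Theta\cdot(\Theta')^{-1}$ until the result has full support. By injectivity the process ends, and running it backwards gives the inverse map. Every step preserves type.
\end{remark}

\begin{proof}[Proof of Proposition~\ref{prop:nogo}]
Let $\Pan$ be any family of involutions as in Conjecture~\ref{conj:pan}. We show by induction on the rank that if $\Pan\cdot\row=\row^{-1}\cdot\Pan$ holds for a root system $\Phi$, possibly reducible, then $\Pan=\Rvac$ for $\Phi$. The proposition then follows from Theorem~\ref{thm:DH}(d).

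Let $\alpha\in\Pi$ and $J=\Pi\setminus\{\alpha\}$. For every antichain $A\subseteq\Phi_J^+$ we have $\row(A)=\{\alpha\}\cup\row_J(A)$. With (iv) and (v), this gives
\[\Pan_J(\row_J(A))=\Pan(\row(A))=\row^{-1}\big(\{\alpha\}\cup\Pan_J(A)\big)=\row_J^{-1}(\Pan_J(A)).\]
By induction, $\Pan_J=\Rvac_J$. By (v) and Theorem~\ref{thm:DH}(b), the maps $\Pan$ and $\Rvac$ agree on all antichains whose support is not full. Armstrong, Stump, and Thomas~\cite{AST} proved that every rowmotion orbit contains such an antichain (see also~\cite[\S3.3]{DH}). Since both maps conjugate $\row$ to $\row^{-1}$, they agree everywhere.
\end{proof}

\end{document}
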